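\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\red}{red}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\title[The nonlinear anisotropic Calder\'on problem]
{The Anisotropic Calder\'on Problem for Nonlinear Elliptic Equations and Boundary Rigidity for Minimal Submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve the Calder\'on problem for arbitrary smooth second order elliptic equations near a nondegenerate solution, on compact manifolds of dimension at least three. Measurements on one open piece of the boundary determine the manifold and the equation up to a contact transformation, and this ambiguity cannot be removed. For quasilinear equations, and for systems with scalar principal symbol, the transformation is a change of the independent and dependent variables. No limiting Carleman weight, analyticity or structure of the nonlinearity is assumed. As a consequence, a Riemannian manifold foliated by nondegenerate minimal submanifolds, of dimension at least three and of any codimension, is determined by the volumes of its minimal submanifolds. We also recover the right hand side of the Monge--Amp\`ere equation from local data.
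\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
The anisotropic form of Calder\'on's problem \cite{Cal} asks whether the boundary values and normal derivatives of the solutions of an elliptic equation determine the equation, and the manifold on which it is posed, up to changes of variables. Throughout, the number of independent variables is
\[
n\geq 3 .
\]
For a long time the main tool for smooth coefficients was complex geometrical optics \cite{SyU}. It requires a limiting Carleman weight (LCW), and so confines the problem to conformally transversally anisotropic (CTA) manifolds \cite{DKSaU, DKLS}. Angulo, Faraco, Guijarro and Salo \cite{AFGS} described the strong restrictions that such weights impose, and a generic metric has none \cite{LS}. For linear equations this obstacle was recently overcome. The preprint \cite{OAI} recovers a smooth metric from harmonic functions measured on one boundary patch, and a companion preprint adds a unitary connection. The preprint \cite{CJLT} recovers a smooth potential on a known manifold.

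For nonlinear equations, the known results treat one class of equations at a time. They include quasilinear conductivities \cite{SuU, CFKKU}, semilinear equations in Euclidean or CTA geometry \cite{FO, LLLS, JNS}, two-dimensional minimal surfaces \cite{ABN, CLLT}, and the planar Monge--Amp\`ere equation \cite{LL}. Each class has its own invariances. Most proofs recover Taylor coefficients of the nonlinearity by testing against products of special solutions.

The purpose of this article is to answer the question for all second order elliptic equations at once, and to identify the exact group of invariances.

\subsection{Nonlinear equations and contact transformations}
Let $M$ be a compact connected smooth $n$-manifold with boundary. Let $J^kM$ be the bundle of $k$-jets of maps $M\to\R^m$. We use coordinates $(x,u,p)$ on $J^1M$ and $(x,u,p,H)$ on $J^2M$. Consider an equation
\begin{equation}\label{eq:F}
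F(x,u,\nabla u,\nabla^2u)=0,
\end{equation}
where $F$ is a smooth $\R^m$-valued function on an open subset of $J^2M$. We say that it is \emph{of Laplace type} if
\[
\partial F^a/\partial H^b_{il}=g^{il}\delta^a_b\quad\text{with $(g^{il})$ positive definite.}
\]
Here $g$ may depend on the whole $2$-jet. Thus for $m=1$ every elliptic equation is of Laplace type, up to sign. The equation is \emph{quasilinear} if $g$ does not depend on $H$. This is automatic when $m\geq2$, by the symmetry of the second derivatives of $F$.

A smooth solution $u$ is \emph{nondegenerate} if the linearization of \eqref{eq:F} at $u$ has trivial Dirichlet kernel. Fix such a solution, a nonempty open set $\Gamma\subset\partial M$, and an inward pointing vector field $\nu$ along $\partial M$. If $f\in C_c^\infty(\Gamma,\R^m)$ is small in $C^{2,\alpha}$, there is a unique solution $u^f$ close to $u$ with boundary values $u+f$, and it is smooth. The measurements are
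\[
\Lambda(f)=\partial_\nu u^f|_\Gamma .
\]
We write $M'=\operatorname{int}(M)\cup\Gamma$. When two manifolds share $\Gamma$, we identify their $1$-jets over $\Gamma$ by identifying the vector fields $\nu$.

A \emph{contact transformation} is a diffeomorphism between open sets of $1$-jets that preserves the kernel of $\vartheta=du-p\,dx$. It acts on $2$-jets, viewed as tangent planes to the graphs $j^1u$, and hence on equations. It is a \emph{point transformation} if it is induced by a diffeomorphism in the variables $(x,u)$.

\begin{thm}\label{thm:main}
For $j=1,2$, let $u_j$ be a nondegenerate solution of an equation $F_j=0$ of Laplace type on $M_j$. Let $\Gamma$ be a nonempty open subset of both boundaries. Suppose that $u_1=u_2$ on $\Gamma$ and that $\Lambda_1(f)=\Lambda_2(f)$ for all small $f$. Then there is a contact transformation $\cC$, from a neighbourhood of $j^1u_1(M_1')$ in $J^1M_1'$ onto a neighbourhood of $j^1u_2(M_2')$ in $J^1M_2'$, such that
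\begin{enumerate}
\item $\cC$ is the identity over $\Gamma$, and maps $j^1u_1(M_1')$ onto $j^1u_2(M_2')$;
\item $\cC$ maps a neighbourhood of $j^2u_1(M_1')$ in $\{F_1=0\}$ onto a neighbourhood of $j^2u_2(M_2')$ in $\{F_2=0\}$.
\end{enumerate}
If both equations are quasilinear, then $\cC$ is a point transformation.

Conversely, if $\Gamma=\partial M_1=\partial M_2$ and such a $\cC$ exists, then $\Lambda_1(f)=\Lambda_2(f)$ for all small $f$.
\end{thm}

The manifolds are not assumed to be diffeomorphic. The restriction to a neighbourhood of the given solution is necessary, since small data do not involve the other values of $F_j$.

\subsection{Minimal submanifolds and the Monge--Amp\`ere equation}
Theorem \ref{thm:main} reduces the inverse problem for a given class of equations to a local question about its symmetries. We answer that question in two cases.

The boundary rigidity problem asks whether the lengths of geodesics joining boundary points determine a metric. Its higher dimensional version replaces lengths by volumes of minimal submanifolds. Let $(Y,\bar g)$ be a compact Riemannian manifold with boundary, of dimension $n+m$ with $m\geq1$. We consider compact connected embedded minimal $n$-submanifolds $\Sigma$ that meet $\partial Y$ transversally, exactly along $\partial\Sigma\neq\emptyset$. Such a $\Sigma$ is \emph{nondegenerate} if no nonzero Jacobi field vanishes on $\partial\Sigma$. Each small deformation of $\partial\Sigma$ within $\partial Y$ then bounds a unique nearby minimal submanifold. We call its volume, as a function of the deformation, the \emph{volume function} of $\Sigma$. When these submanifolds are minimizing, it is the least volume spanned by the given boundary.

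A \emph{minimal foliation} of $Y$ is a proper submersion $\pi$ from $Y\setminus Z$ onto an $m$-manifold whose fibres are nondegenerate minimal submanifolds as above. Here $Z$ is a closed nowhere dense subset of $\partial Y$. Parallel affine subspaces in a Euclidean ball give the model example.

\begin{thm}\label{thm:minimal}
Let $(Y_1,\bar g_1)$ and $(Y_2,\bar g_2)$ have the same boundary and induce the same metric on it.
\begin{itemize}
\item[i)] Let $\Sigma_j\subset Y_j$ be nondegenerate minimal $n$-submanifolds with trivial normal bundles and the same boundary. Suppose that their volume functions agree on the deformations supported near one boundary point. Then the interiors of $\Sigma_1$ and $\Sigma_2$ have isometric neighbourhoods in $Y_1$ and $Y_2$.
\item[ii)] Suppose that $Y_1$ and $Y_2$ have minimal foliations that agree on the boundary, and that corresponding leaves have the same volume function. Then there is an isometry $Y_1\to Y_2$ equal to the identity on the boundary.
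\end{itemize}
\end{thm}

The closest earlier result is due to Alexakis, Balehowsky and Nachman \cite{ABN}. They treat $3$-manifolds foliated by area minimizing discs, under a further hypothesis such as being nearly Euclidean or thin. See \cite{BLST} for results based on analyticity. Theorem \ref{thm:minimal} has no assumption of either kind, but it does not cover $n\leq2$.

\begin{cor}\label{cor:MA}
Let $\Omega\subset\R^n$ be a smooth bounded strictly convex domain, and let $\Gamma\subset\partial\Omega$ be open and nonempty. Let $u_j\in C^\infty(\overline\Omega)$ have positive definite Hessian and solve $\det\nabla^2u=\psi_j(x)$. If $u_1=u_2$ on $\Gamma$ and $\Lambda_1(f)=\Lambda_2(f)$ for all small $f$, then $\psi_1=\psi_2$ and $u_1=u_2$ in $\Omega$.
\end{cor}

\subsection{Linear equations}
The linearization of \eqref{eq:F} is an operator
\begin{equation}\label{eq:P}
P=g^{il}\partial_i\partial_l+b^i\partial_i+q ,
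\end{equation}
where $g$ is a Riemannian metric and $b^i,q$ are smooth real $m\times m$ matrices. It need not be symmetric or positive, so we need the following form of the results of \cite{OAI, CJLT}. We write $v^\varphi$ for the solution of $Pv=0$ with boundary values $\varphi$.

\begin{thm}\label{thm:linear}
Let $P_j$ be operators of the form \eqref{eq:P} on $M_j$, with trivial Dirichlet kernel. Suppose that $\partial_\nu v_1^\varphi=\partial_\nu v_2^\varphi$ on $\Gamma$ for all $\varphi\in C_c^\infty(\Gamma,\R^m)$. Then there are a conformal diffeomorphism $\Psi:(M_1',g_1)\to(M_2',g_2)$, equal to the identity on $\Gamma$, and a smooth map $c:M_1'\to GL_m(\R)$, such that $v_2^\varphi\circ\Psi=c\,v_1^\varphi$ for all such $\varphi$.
\end{thm}

We prove this tool in full. The plan of the proof is taken from \cite{OAI, CJLT}. One continues a mixed Green kernel towards the diagonal, uses it to transfer solutions from one operator to the other, and shrinks the excluded tube by a bootstrap. In place of their estimates on spherical harmonics we use a Morawetz identity for $\Delta_x-\Delta_y$, in the spirit of \cite{CKSTT}, and the finite type of the conformal Killing equation.

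The passage to nonlinear equations uses no higher order linearization. Theorem \ref{thm:linear} gives a diffeomorphism $\Psi_f$ for each $f$, and at first sight $\Psi_f(x)$ depends on all of $f$. We show that it depends only on the $1$-jet of $u_1^f$ at $x$. The reason is that the data determine a Pfaffian system on the space of pairs $(f,x)$. Its Cauchy characteristics, in the sense of Cartan, are the families of solutions that share a $1$-jet.

Sections \ref{sec2}--\ref{sec4} prove a local continuation result for linear operators. Section \ref{sec2} constructs the mixed kernel, Section \ref{sec3} contains the Morawetz estimate, and Section \ref{sec4} carries out the bootstrap. Theorem \ref{thm:linear} is proved in Section \ref{sec5}, Theorem \ref{thm:main} in Section \ref{sec6}, and the applications in Section \ref{sec7}.

\section{The mixed Green kernel}\label{sec2}

An \emph{equivalence} from $P_1$ to $P_2$ consists of a diffeomorphism $\Psi$ between open sets and a smooth invertible matrix $c$ such that, for some positive function $\mu$,
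\begin{equation}\label{eq:equiv}
v_2\circ\Psi=c\,v_1\quad\Longrightarrow\quad (P_2v_2)\circ\Psi=\mu\,c\,P_1v_1 .
\end{equation}
In that case $g_1=\mu\Psi^*g_2$. By a \emph{Green kernel} of $P$ we mean the kernel $G(x,y)$ of a pseudodifferential operator of order $-2$ that is a fundamental solution of $P$ in $y$ and of the transpose $P^t$ in $x$. Thus $v(y)=\int G(x,y)Pv(x)\,dx$ for compactly supported $v$.

\begin{prop}\label{prop:local}
Let $P_1,P_2$ be defined near $0\in\R^n$, with Green kernels $G_1,G_2$. Let $W$ be one side of a smooth hypersurface through $0$. Suppose that $P_1=P_2$ in $W$ and $G_1=G_2$ in $W\times W$. Then near $0$ there is an equivalence from $P_1$ to $P_2$ which is the identity in $W$.
\end{prop}

The proof ends in Section \ref{sec4}. We use freely the interior estimates and the unique continuation property for \eqref{eq:P}. In this section $\|\cdot\|_D$ is the norm of $L^2(D)$.

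A function $\theta$ with $d\theta\neq0$ is a \emph{strict weight} if $\Hess_g\theta(e,e)+\Hess_g\theta(e',e')>0$ for all orthonormal $e,e'$ with $e$ parallel to $\nabla\theta$. The case of equality defines an LCW. A strict weight gives the Carleman estimate
\begin{equation}\label{eq:carleman}
\tau^{3/2}\|e^{\tau\theta}v\|\leq C\|e^{\tau\theta}Pv\|
\end{equation}
for large $\tau$ and $v$ supported in a fixed compact set, uniformly under small perturbations of $P$ \cite[Chapter 28]{Hor}.

A \emph{bisolution} is a matrix function $K(x,y)$ whose rows solve $P_1^tv=0$ in $x$ and whose columns solve $P_2v=0$ in $y$. The operator $P_1^t+P_2$ has the form \eqref{eq:P} on the product, so bisolutions are smooth and have the unique continuation property. The next two lemmas appear, for scalar operators, in \cite[Section 3]{CJLT}; see also \cite{OAI}.

\begin{lem}\label{lem:cross}
For $j=1,2$, let $S_j,O_j$ be nonempty open subsets of a connected open set $D_j$. Suppose that the solutions of $P_1^tv=0$ in $D_1$, and of $P_2v=0$ in $D_2$, satisfy
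\begin{equation}\label{eq:interp}
\|v\|_{O_j}\leq C\|v\|_{S_j}^{\gamma_j}\|v\|_{D_j}^{1-\gamma_j},\qquad 0<\gamma_j<1,\quad\gamma_1+\gamma_2>1 .
\end{equation}
Let $K$ be an $L^2$ bisolution on $(D_1\times S_2)\cup(S_1\times D_2)$. Then there is a bisolution on $(O_1\cup S_1)\times(O_2\cup S_2)$ that agrees with $K$ where both are defined. Its norm is at most a constant, depending only on $C,\gamma_1,\gamma_2$, times that of $K$.
\end{lem}

\begin{proof}
We may assume that $S_j\subset O_j$ and that $K$ has norm one. Let $\mathcal R$ be the restriction to $S_2$, acting on the Hilbert space of $L^2$ solutions in $D_2$. It is injective. For $k\geq0$ let $\Pi_k$ be the spectral projection of $|\mathcal R|$ for $(e^{-k-1},e^{-k}]$, and put $B_k=(\mathcal R^*\mathcal R)^{-1}\Pi_k\mathcal R^*$. Then
\[
\|B_k\|\leq e^{k+1},\qquad \|\mathcal RB_k\|\leq1,\qquad B_k\mathcal R=\Pi_k .
\]
Define bisolutions on $D_1\times D_2$ by $K_k(x,\cdot)=B_k(K(x,\cdot)|_{S_2})$. For $x\in S_1$ this equals $\Pi_kK(x,\cdot)$. Hence \eqref{eq:interp} in $y$ gives
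\[
\|K_k\|_{D_1\times O_2}\lesssim e^{(1-\gamma_2)k},\qquad\|K_k\|_{S_1\times O_2}\lesssim e^{-\gamma_2k}.
\]
By \eqref{eq:interp} in $x$ and H\"older's inequality, $\|K_k\|_{O_1\times O_2}\lesssim e^{(1-\gamma_1-\gamma_2)k}$. So $\sum K_k$ converges, and it equals $K$ on $S_1\times O_2$.

The function $K(x,\cdot)|_{S_2}$ lies in the closure of the range of $\mathcal R$ for $x\in S_1$, and so for all $x\in D_1$ by unique continuation. Since $\sum\mathcal RB_k$ is the projection onto this closure, the sum also equals $K$ on $O_1\times S_2$.
\end{proof}

\begin{lem}\label{lem:hartogs}
Let $\theta_1,\theta_2$ be strict weights for $P_1,P_2$ that vanish at $x_0,y_0$ respectively. Let $\rho$ be a smooth function with $\rho(x_0,y_0)=0$ and
\[
\rho(x,y)\geq\theta_1(x)+\theta_2(y)+c_0(|x-x_0|^2+|y-y_0|^2),\qquad c_0>0 .
\]
Then every bisolution defined in $\{\rho>0\}$ near $(x_0,y_0)$ extends to a neighbourhood of $(x_0,y_0)$.
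\end{lem}

\begin{proof}
Take coordinates $(\theta_j,z_j)$ centred at the two points. Fix $\beta>0$ so small that $\phi(\theta_j)=\theta_j-\beta\theta_j^2$ is still strict. Choose successively a small $R$, then $\ell\ll c_0R^2$, then $\eta\ll\beta\ell^2$. Put
\begin{align*}
D_j&=\{|z_j|<R,\ -\ell<\theta_j<\ell+3\eta\},\\
S_j&=D_j\cap(\{\theta_j>\ell+\eta\}\cup\{|z_j|>R/2\}),\\
O_j&=\{|z_j|<R/2,\ -\eta<\theta_j<\ell+2\eta\}.
\end{align*}
The closures of $D_1\times S_2$ and $S_1\times D_2$ lie in $\{\rho>0\}$. Take a cutoff in $D_j$ that equals one on $O_j$ and has gradient supported in $S_j\cup\{\theta_j<-\ell+\eta\}$. Apply \eqref{eq:carleman}, with the weight $\phi(\theta_j)$, to this cutoff times a solution, and optimize in $\tau$. We obtain \eqref{eq:interp} with
\[
\gamma_j=\frac{\phi(-\eta)-\phi(-\ell+\eta)}{\phi(\ell+3\eta)-\phi(-\ell+\eta)}=\frac{1+\beta\ell}2+O(\eta/\ell)>\frac12 .
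\]
Lemma \ref{lem:cross} gives a bisolution on $O_1\times O_2$ that agrees with the given one for $\theta_2>\ell+\eta$. Since $\rho$ increases with $\theta_2$, unique continuation gives agreement wherever $\rho>0$.
\end{proof}

We now rescale the situation of Proposition \ref{prop:local}. Choose linear coordinates in which $g_j(0)=I$ and $W=\{x_n<O(|x'|^2)\}$. Dilate by $1/\delta$, and translate by $O(\delta^{1/2})$ so that $W$ contains $\R^n_-\cap B(0,\delta^{-1/4})$, where $\R^n_-=\{x_n<0\}$. As $\delta\to0$, the original base point tends to $0$ and $P_j\to\Delta$ in $C^\infty_{\rm loc}$. Off the diagonal, $G_j$ tends to the Newtonian kernel $G_0$ times the identity matrix. These conventions are in force until the end of Section \ref{sec4}.

For small $\beta>0$, the functions $\pm\log|x|+\beta\log^2|x|$ are strict weights for $\Delta$ on a given annulus. Hence, for fixed concentric balls $B_b$ and small $\delta$, \eqref{eq:carleman} gives the three spheres inequalities
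\begin{align}
\|v\|_{B_b}&\lesssim\|v\|_{B_{b_0}}^{\gamma}\|v\|_{B_R}^{1-\gamma},&\gamma&<\frac{\log(R/b)}{\log(R/b_0)},\label{eq:in}\\
\|v\|_{B_{3R}\setminus B_a}&\lesssim\|v\|_{B_{3R}\setminus B_R}^{\gamma}\|v\|_{B_{3R}\setminus B_{a_0}}^{1-\gamma},&\gamma&<\frac{\log(a/a_0)}{\log(R/a_0)},\label{eq:out}
\end{align}
where $b_0<b<R$ and $a_0<a<R$. Both exponents are sharp because $\log|x|$ is an LCW, and the next proof depends on this.

\begin{lem}\label{lem:mixed}
Fix $s,R_0>0$. For small $\delta$ there is a bisolution $K$ on $\{|x|,|y|<R_0,\ |x-y|>s\}$ that equals $G_1$ when $y\in\R^n_-$. Moreover $K\to G_0$ in $C^\infty_{\rm loc}$ as $\delta\to0$.
\end{lem}

\begin{proof}
We start from the bisolution that equals $G_1$ for $y\in\R^n_-$ and $G_2$ for $x\in\R^n_-$. In the first two steps, the balls $B_b$ are centred at a point $o\in\R^n_-$.

\smallskip\noindent{\it Step 1.} Let $C$ be large. Take
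\[
D_1=B_{4CR}\setminus\overline B_{CR/2},\quad O_1=B_{3CR}\setminus\overline B_{CR},\quad D_2=B_{CR/4},\quad O_2=B_R,
\]
and $S_j=D_j\cap\R^n_-$. By scaling and a chain of balls, \eqref{eq:interp} holds with some $\gamma_1>0$ that depends only on $n$. By \eqref{eq:in}, with centre $o-Re_n$ and radii $R,2R,CR/5$, we can take $\gamma_2\to1$ as $C\to\infty$. So for some $C=C(n)$ and any $R$, Lemma \ref{lem:cross} defines $K$ on $(B_{3CR}\setminus\overline B_{CR})\times B_R$.

\smallskip\noindent{\it Step 2.} Let $b<a$. Choose $b_0<a_0<b$ with $B_{a_0}\subset\R^n_-$ and $a/a_0>b/b_0$. Take
\[
D_1=B_{3CR}\setminus\overline B_{a_0},\qquad S_1=B_{3CR}\setminus\overline B_{CR},\qquad O_1=B_{3CR}\setminus\overline B_a,
\]
and $D_2=B_R$, $S_2=B_{b_0}$, $O_2=B_b$. For large $R$ we have
\[
\frac{\log(a/a_0)}{\log(CR/a_0)}>\frac{\log(b/b_0)}{\log(R/b_0)},
\]
so \eqref{eq:in} and \eqref{eq:out} allow $\gamma_1+\gamma_2>1$. Thus Step 1 and Lemma \ref{lem:cross} define $K$ on $O_1\times O_2$. By unique continuation in $y$, it equals $G_1$ for $y\in\R^n_-$ and $G_2$ for $x\in\R^n_-$. The same construction works with $x$ and $y$ interchanged.

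\smallskip\noindent{\it Step 3.} Let $\omega$ be a unit vector with $\omega\cdot e_n\neq0$, and let $h'>h$. Take $o$ far away on the line $\R\omega$. Then Step 2 defines $K$ on the product of $\{x\cdot\omega>h'\}$ and $\{y\cdot\omega<h\}$, both intersected with a ball as large as we wish.

Choose an orthonormal basis $\omega_1,\dots,\omega_n$ with $\omega_i\cdot e_n\neq0$ for all $i$. Finitely many such products, with $\omega=\pm\omega_i$, cover the set in the statement. Suppose that two of them contain the same point of this set. The intersection of their $x$-factors is convex. Since $n\geq3$, it contains a long segment in the direction of some $\omega_l$, and so it meets $\R^n_-$. There both functions equal $G_2$. Hence they agree, and $K$ is well defined.

The bounds are uniform in $\delta$. Every limit of $K$ is harmonic in $x$ and equals $G_0$ for $x\in\R^n_-$, so it is $G_0$.
\end{proof}

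\section{A Morawetz estimate near the diagonal}\label{sec3}

Put
\[
\sigma(x)=|x+e_n|^{-2},\qquad\Omega_t=\{\sigma>t,\ x_n>-\tfrac12\},\qquad\tfrac12\leq t\leq2 .
\]
The sets $\Omega_t$ are convex, lie in $B(0,2)$, and satisfy a uniform cone condition. We have $0\in\Omega_{3/4}$, $\Omega_2\subset\R^n_-$, and $\sigma\leq4$ on $\Omega_{1/2}$.

Let $\frac12\leq t\leq\frac34$, let $a$ be large, and let $a/10\leq\lambda\leq a^2$. Define
\[
r=e^{-a-\lambda(\sigma-t)},\qquad\tilde g=r^{-2}\sigma^2g_1,\qquad\rho(x,y)=\operatorname{dist}_{\tilde g}(x,y).
\]
Thus $r$ is the local Euclidean size of a unit ball of $\tilde g$. We also write
\[
\eps=\lambda r,\qquad\kappa=\lambda r^2,\qquad L=r^{-1/10}.
\]
In estimates these functions are evaluated at $y\in\Omega_t$, where $r\leq e^{-a}$ and $\lambda\leq L$.

The constants in $\lesssim$ do not depend on $t,a,\lambda$ or on the small number $\delta$. An exponent $C$ depends only on $n$ and may change from line to line. In this section we assume that
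\begin{equation}\label{eq:Esmall}
\text{the coefficients of $E=P_2-P_1$ and their gradients are $O(r^3)$ in $\Omega_t$.}
\end{equation}

For a tangent vector $V=(V_1,V_2)$ at $(x,y)$, let $V^\perp$ consist of the components of $V_1,V_2$ orthogonal to the geodesic from $y$ to $x$.

\begin{lem}\label{lem:geometry}
For $y\in\Omega_t$ and $0<\rho\leq2L$, the function $\rho$ is smooth and comparable to $|x-y|/r$. In the metric $\tilde g\oplus\tilde g$ it satisfies
\[
|\Hess\rho|\lesssim\rho^{-1},\qquad\Hess\rho(V,V)\gtrsim\kappa\rho|V^\perp|^2,\qquad|\Delta_x\rho-\Delta_y\rho|\lesssim\eps^3\rho^2 .
\]
\end{lem}

\begin{proof}
In the coordinates $\lambda(x-y)$, the metric $\eps(y)^2\tilde g$ is uniformly positive and has bounded derivatives on a ball of fixed size. Its distance function is $d=\eps\rho\ll1$. This gives the smoothness, the comparison with $|x-y|/r$, and the first inequality. For the rescaled metric, both $\Delta_xd$ and $\Delta_yd$ equal
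\[
(n-1)/d-\tfrac d3\operatorname{Ric}(\dot\gamma,\dot\gamma)+O(d^2),
\]
with the Ricci tensor taken at the midpoint of the geodesic $\gamma$. Scaling back gives the third inequality.

In the coordinates $x^*=\sigma(x)(x+e_n)$, the metric $\sigma^2|dx|^2$ is Euclidean and $\sigma=|x^*|^2$. So $\hat g=\sigma^2g_1$ has small curvature, and $\Hess_{\hat g}\sigma$ is close to $2\hat g$. The sectional curvature of $e^{2\phi}\hat g$ on a plane $\Pi$ is
\[
e^{-2\phi}\big(\operatorname{sec}_{\hat g}(\Pi)-\tr_\Pi\Hess_{\hat g}\phi-|\nabla\phi|^2+|\nabla^\Pi\phi|^2\big),
\]
where $\nabla^\Pi\phi$ is the projection of $\nabla\phi$ to $\Pi$. With $\phi=-\log r$, this is at most $-\kappa$ along $\gamma$. Let $J$ be the normal Jacobi field with end values $V^\perp$. The second variation formula gives
\[
\Hess\rho(V,V)\geq\int_0^\rho(|J'|^2+\kappa|J|^2).
\]
Since $\kappa\rho^2\leq1$, the right side is $\gtrsim\kappa\rho|V^\perp|^2$.
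\end{proof}

\begin{lem}\label{lem:across}
A bisolution defined in $\{\rho>\frac12\}$, near a point with $\rho=\frac12$ and $y\in\Omega_t$, extends to a neighbourhood of that point.
\end{lem}

\begin{proof}
Choose $\theta_1(x)$ and $\theta_2(y)$ that vanish at the point and satisfy there
\[
d\theta_1+d\theta_2=d\rho,\qquad\Hess_{\tilde g}\theta_j=c_1\kappa\,(\tilde g-\tfrac32\,d\theta_j^2),
\]
with a small constant $c_1>0$. They are strict weights for $\tilde g$, with margin $c_1\kappa/2\gg r^3$. Strictness is conformally invariant, so by \eqref{eq:Esmall} they are strict for $P_1$ and $P_2$. By Lemma \ref{lem:geometry}, the Hessian of $\rho-\theta_1-\theta_2$ is positive definite at the point. Now apply Lemma \ref{lem:hartogs} to $\rho-\frac12$.
\end{proof}

The next estimate imposes no boundary condition at $\rho=1$. This is possible because the level sets of $\rho$ are characteristic for $\Delta_x-\Delta_y$.

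\begin{prop}\label{prop:morawetz}
Let $U(x,y)$ be smooth in $\{\rho\geq1\}$. Suppose that it vanishes for $\rho\geq L$, and for $y$ outside a compact subset of $\Omega_t$. If $a$ is large, then
\[
\iint_{3/2<\rho<4}r^C|U|^2\,dx\,dy\lesssim\iint_{\rho>1}r^{-C}\big(|P_1^tU|^2+|P_2U|^2\big)\,dx\,dy .
\]
\end{prop}

\begin{proof}
Write $\tilde g=e^{2\phi}g_1$. Multiply $U$ by $e^{-(n-2)(\phi(x)+\phi(y))/2}$, and replace each operator $P$ by $e^{-(n+2)\phi/2}Pe^{(n-2)\phi/2}$. From now on, norms, derivatives and integrals refer to $\tilde g\oplus\tilde g$. These changes cost only fixed powers of $r$. By the conformal covariance of the Yamabe operator, $P_1^t$ and $P_1$ take the form
\[
\Delta+O(r)\nabla+O(\eps^2),
\]
and \eqref{eq:Esmall} remains valid in the new norms.

Let $w=(\rho-1)^p$, where $p=p(n)$ is fixed below, and put $\omega=\rho w$. Note that $w'\geq w/\rho\geq\kappa\omega$. With integrals over $\{\rho>1\}$, set
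\[
I=\int\omega\big(|P_1^tU|^2+|P_2U|^2\big),\qquad \mathcal E=\int\kappa\omega\big(|\nabla U|^2+\rho^{-2}|U|^2\big).
\]
It is enough to prove that $\mathcal E\lesssim I$. Below, $o(1)$ refers to $a\to\infty$.

\smallskip\noindent{\it Step 1: the Morawetz identity.} Let $\gamma$ be the matrix of second order coefficients of $P_2$. Put
\[
h=\gamma(d_y\rho,d_y\rho)^{-1},\qquad \mathcal G=\tilde g^{-1}\oplus(-h\gamma),\qquad X=\mathcal G\,d\rho,\qquad QU=\dv(\mathcal G\,dU).
\]
Then $X\rho=0$, and $\mathcal G$ differs from $\tilde g^{-1}\oplus(-\tilde g^{-1})$ by $O(r^3)$ in $C^1$. It follows that
\[
QU=P_1^tU-hP_2U+O(r|\nabla U|+\eps^2|U|),\qquad\dv(wX)=O(\eps^3\rho^2w),
\]
where the second bound uses Lemma \ref{lem:geometry}. Integrating by parts in each component of $U$, we get
\begin{align*}
-\int QU\cdot wXU={}&\int w'|XU|^2+\int w\Hess\rho(\mathcal G\,dU,\mathcal G\,dU)\\
&-\frac12\int\dv(wX)\,\mathcal G(dU,dU)+\int O(r^3)\,w|\nabla U|^2 .
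\end{align*}
We use Lemma \ref{lem:geometry} and the inequality $w|QU||XU|\leq\frac12w'|XU|^2+\omega|QU|^2$. The quantities $r^2/\kappa$, $\eps^4\rho^2/\kappa$ and $\eps^3\rho/\kappa$ are all $o(1)$. Therefore
\begin{equation}\label{eq:mor}
\int\big(w'|XU|^2+\kappa\omega|\nabla^\perp U|^2\big)\lesssim I+o(1)\mathcal E .
\end{equation}

\smallskip\noindent{\it Step 2: the radial derivative.} Fix $y$, and let $U_\rho$ be the radial derivative in $x$. Put $\omega_1=\int_1^\rho\omega$, so that $\omega_1\leq\rho\omega/p$. Multiply $\Delta_xU$ by $\omega_1U_\rho$ and integrate by parts in $x$. This gives
\[
\int\omega|U_\rho|^2\leq\int\omega|\nabla_x^\perp U|^2+\frac{C(n)}p\int\omega|\nabla_xU|^2+2\int\rho\omega|\Delta_xU||U_\rho| .
\]
Here $\rho|\Delta_xU|\leq\rho|P_1^tU|+o(1)(|\nabla_xU|+|U|/\rho)$. Since $(\rho^{n-2}\omega)'\geq\rho^{n-3}\omega$, Hardy's inequality along rays gives $\int\omega\rho^{-2}|U|^2\lesssim\int\omega|U_\rho|^2$. For $p=p(n)$ large, we conclude that
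\[
\int\omega\big(|\nabla_xU|^2+\rho^{-2}|U|^2\big)\lesssim\int\omega\big(|\nabla_x^\perp U|^2+\rho^2|P_1^tU|^2\big).
\]
Multiply by $\kappa(y)$ and integrate in $y$. The one component of $\nabla U$ not yet controlled is the radial derivative in $y$, and it is bounded by $|XU|+|U_\rho|+O(r^3)|\nabla U|$. Together with \eqref{eq:mor}, this gives $\mathcal E\lesssim I+o(1)\mathcal E$.
\end{proof}

\section{Local continuation of an equivalence}\label{sec4}

\subsection{The transfer operator}
Write $G=G_1$, and take $K$ from Lemma \ref{lem:mixed} with $R_0=10$. For a given $y$, we call the compact set around $y$ on which $K(\cdot,y)$ is undefined the \emph{hole}. If $P_1v=0$ in a neighbourhood of the hole, put
\begin{equation}\label{eq:T}
Tv(y)=\int K(x,y)P_1(\chi v)(x)\,dx,
\end{equation}
where the cutoff $\chi$ is supported in that neighbourhood and equals one near the hole. This does not depend on $\chi$, and $P_2Tv=0$. If $v$ is a bounded solution in $B(0,10)$, then $Tv-v\to0$ in $C^\infty(B(0,5))$ as $\delta\to0$. Also $Tv=v$ in $\R^n_-$, and hence in $W$ by unique continuation.

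Call a multi-index $\alpha$ \emph{reduced} if $\alpha_n\leq1$. A differential operator is reduced if it involves only such derivatives. Every differential operator $Q$ can be written uniquely as $\red Q+Q'P_1$ with $\red Q$ reduced. In particular, the $k$-jet of a solution of $P_1v=0$ is determined by its reduced derivatives of order at most $k$.

Let $\cV_k$ be the space of solutions in $B(0,10)$ whose boundary values are those of harmonic polynomials of degree at most $k$. For small $\delta$, the reduced derivatives of order at most $k$ at any $y\in B(0,5)$ are linear coordinates on $\cV_k$, because this is true for $\Delta$.

We fix a large integer $k=k(n)$, specified below, and put $N=10k$. For reduced $\alpha$ with $|\alpha|\leq N$, let $v_{\alpha,y}$ be the matrix with columns in $\cV_N$ such that $\partial^\beta v_{\alpha,y}(y)=\delta_{\alpha\beta}I$ for all reduced $\beta$ with $|\beta|\leq N$. Define
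\[
a_\alpha(y)=(Tv_{\alpha,y})(y),\qquad D=\sum_\alpha a_\alpha\partial^\alpha .
\]

We now fix the gauge. Consider the equations for $z$
\[
\tr\big[(Tv_{0,y})(z)^{-1}(Tv_{e_i,y})(z)\big]=0,\qquad1\leq i\leq n .
\]
As $\delta\to0$ they converge to $m(z_i-y_i)=0$. So on $B(0,4)$ they define a diffeomorphism $z=\Psi(y)$ close to the identity. Put $c(y)=(Tv_{0,y})(\Psi(y))$. In $W$ we have $\Psi=\mathrm{id}$ and $c=I$.

Replace $Tv$ by $c^{-1}(Tv)\circ\Psi$ and transform $P_2$ accordingly. Then multiply $P_2$ by a positive function so that $E=P_2-P_1$ is reduced. After these changes,
\[
D=I+A,\qquad A=A_1+\dots+A_N,
\]
where $A_i$ is homogeneous of order $i$ and the coefficients of $A_1$ have trace zero. Both $A$ and $E$ vanish in $W$, and they tend to zero in $C^\infty$ as $\delta\to0$. To prove Proposition \ref{prop:local}, it is enough to show that $E=0$ in $\Omega_{3/4}$.

Finally, we redefine the kernel by
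\[
K(x,y)=T(G(x,\cdot))(y),\qquad\Theta=K-G\qquad(|x-y|<2).
\]
Then $K$ is a bisolution, $\Theta=0$ for $y\in\R^n_-$, and
\begin{equation}\label{eq:Theta}
P_1^t\Theta=0,\qquad P_2\Theta=-EG .
\end{equation}
Formula \eqref{eq:T} still holds, as one sees by applying $T$ to $\chi v=\int G(x,\cdot)P_1(\chi v)\,dx$. Whenever $K$ is continued to the outside of a smaller ball, we extend $T$ by \eqref{eq:T}. The identity $K(x,y)=T(G(x,\cdot))(y)$ then persists, by unique continuation in $x$.

\subsection{Approximate intertwining operators}
Let $\alpha(t)$ be the sum of the $C^1(\Omega_t)$ norms of the coefficients of $A$ and $E$. The next lemma says that if $T$ is nearly a differential operator, then it is nearly the identity.

\begin{lem}\label{lem:rigid}
For small $\delta$ and $\frac12\leq t\leq2$,
\[
\alpha(t)^2\lesssim\sup\big\{|Tv(y)-Dv(y)|:\ y\in\Omega_t,\ v\in\cV_{N+2},\ \|v\|_\infty\leq1\big\}.
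\]
\end{lem}

\begin{proof}
All norms are taken over $\Omega_t$. Let $v$ run over a normalized basis of $\cV_{N+2}$, and put $R_v=Tv-Dv$. Since $P_2Dv=-P_2R_v$, the coefficients of $\red(P_2D)$ are combinations of the functions $P_2R_v$ with uniformly smooth coefficients. From $P_2D=E+[P_1,A]+EA+DP_1$ we obtain
\begin{equation}\label{eq:intertwine}
E+\red[P_1,A]=Q,\qquad\|Q\|_{C^j}\lesssim\sum_v\|R_v\|_{C^{j+2}}+\|E\|_{C^j}\|A\|_{C^{j+2}} .
\end{equation}

Regard $A_i$ as a polynomial in $\xi$. Let $\mathcal KA_i$ be the remainder of $2g_1^{lj}\xi_l\partial_jA_i$ after division by $g_1^{lj}\xi_l\xi_j$, as polynomials in $\xi_n$. For $i\geq2$, the terms of order $i+1$ in \eqref{eq:intertwine} express $\mathcal KA_i$ linearly in terms of $Q$, of $A_i$ itself, and of derivatives of $A_{i+1},\dots,A_N$. The same holds for $i=1$ after taking trace free parts, because the second order part of $E$ is scalar and $\mathcal KA_1$ is trace free.

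For the Euclidean metric, $\mathcal K$ is the conformal Killing operator. Its symbol at $\eta\in\mathbb C^n\setminus\{0\}$ is multiplication by $2\eta\cdot\xi$ in $\mathbb C[\xi]/(\xi\cdot\xi)$. This ring is an integral domain because $n\geq3$, so the symbol is injective. By the Nullstellensatz, there is then an $\ell$ such that all derivatives of $A_i$ of order $\ell$ are linear combinations of the derivatives of $\mathcal KA_i$ of order $\ell-1$; see \cite{Smith}. This says that a certain matrix is injective. So it remains true for $g_1$ when $\delta$ is small, up to derivatives of $A_i$ of order less than $\ell$.

The $(\ell-1)$-jet of $A_i$ therefore satisfies an inhomogeneous linear ODE along each line parallel to $e_n$. Every point of $\Omega_t$ is joined within $\Omega_t$, along such a line, to $\R^n_-$, where $A=0$. We apply Gronwall's inequality for $i=N,N-1,\dots,1$, and then use \eqref{eq:intertwine} to bound $E$. For some $j$ depending only on $n$ and $N$, this gives
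\[
\alpha(t)\lesssim\sum_v\|R_v\|_{C^j}+\|E\|_{C^j}\|A\|_{C^j}.
\]
Now use the interpolation inequality $\|\cdot\|_{C^j}^2\lesssim\|\cdot\|_{C^0}\|\cdot\|_{C^{2j}}$. The $C^{2j}$ norms of $R_v$, $A$ and $E$ tend to zero with $\delta$. So the last term is $o(1)\alpha(t)$, and the lemma follows.
\end{proof}

\subsection{Shrinking the hole}
We use the notation of Section \ref{sec3}, with $\lambda=a^2$ unless stated otherwise. Let $r(t')$ be the value of $r$ on $\{\sigma=t'\}$, and put $s=e^{-2a}$. We say that $\mathcal H(t,a)$ holds if
\begin{enumerate}
\item[(a)] $\alpha(t')\leq r(t')^{2k}$ for $t\leq t'\leq2$;
\item[(b)] $K$ continues as a bisolution to $\{y\in\Omega_t,\ s<|x-y|<2\}$, and $|\Theta|\leq s^{k/2}$ there.
\end{enumerate}

\begin{lem}\label{lem:step}
Let $k=k(n)$ be large. If $a$ is large and $\frac12\leq t\leq\frac34$, then $\mathcal H(t,a)$ implies $\mathcal H(t+5/a,\sqrt2\,a)$.
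\end{lem}

\begin{proof}
{\it Step 1: continuation to $\{\rho>\frac12\}$.} Let $\rho_\lambda$ be the distance defined with a slope $\lambda\in[a/10,a^2]$. By (a), condition \eqref{eq:Esmall} holds for all these slopes. Let $Z_\lambda$ be the union of the diagonal and the set
\[
\{(x,y):\ y\in\Omega_t,\ y_n\geq0,\ |x-y|\leq s,\ \rho_\lambda(x,y)\leq\tfrac12\}.
\]
If $\lambda(\sigma(y)-t)\leq a/2$, then $|x-y|\leq s$ implies $\rho_\lambda<\frac14$. This has three consequences. First, $K$ is defined outside $Z_{a/10}$. Second, $Z_\lambda$ decreases as $\lambda$ grows, since $\tilde g$ increases where $\sigma>t$. Third, the set $Z_\lambda\cap\{\rho_\lambda=\frac12\}$ is compact.

Suppose that $K$ continues outside $Z_{\lambda'}$ for all $\lambda'<\lambda$. Then it continues outside their intersection, which is $Z_\lambda$. Suppose next that it continues outside $Z_\lambda$. Lemma \ref{lem:across} continues it across the compact set just mentioned. The local continuations, restricted to thin collar boxes, agree with each other and with $K$ by unique continuation. So $K$ continues outside $Z_{\lambda'}$ for some $\lambda'>\lambda$. In this way we reach $\lambda=a^2$.

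\smallskip\noindent{\it Step 2: Taylor expansion.} Let $\cN(y)$ be the Euclidean $L^2$ norm of $\Theta(\cdot,y)$ on $\{2<\rho<3\}$. Let $v$ be a solution in $B(y,d)$ with $|v|\leq1$, where $r\ll d\leq1$. For $j\leq N$, the solution
\[
v'=v-\sum_{|\alpha|\leq j}v_{\alpha,y}\,\partial^\alpha v(y)
\]
has zero $j$-jet at $y$. Its $C^{j+1}$ norm on $B(y,d/2)$ is $O(d^{-j-1})$. Apply \eqref{eq:T} to $v'$, with $d\chi$ supported in $\{2<\rho<3\}$. The kernel $G$ contributes $v'(y)=0$, and so
\begin{equation}\label{eq:taylor}
\Big|Tv(y)-\sum_{|\alpha|\leq j}a_\alpha(y)\partial^\alpha v(y)\Big|\lesssim r^{-C}(r/d)^j\cN(y).
\end{equation}
We use this with $j=k$ for $G(x,\cdot)$, and take (a) into account. For $d=|x-y|\gg r$ we obtain
\begin{equation}\label{eq:outer}
|\Theta(x,y)|\lesssim r^{2k-C}d^{-k}+r^{-C}(r/d)^k\cN(y).
\end{equation}

\smallskip\noindent{\it Step 3: a polynomial bound.} Apply Proposition \ref{prop:morawetz} to
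\[
U=\chi_1(\lambda(\sigma(y)-t))\,\chi_2(\rho/L)\,\Theta .
\]
Here $\chi_1$ passes from $0$ to $1$ on $[1,2]$, and $\chi_2$ passes from $1$ to $0$ on $[\frac12,1]$. The support condition holds because $\Theta=0$ for $y\in\R^n_-$. Put $t_1=t+2/\lambda$. The left side of the estimate is at least the finite number
\[
S=\iint_{y\in\Omega_{t_1},\ 3/2<\rho<4}r^C|\Theta|^2 .
\]

On the right side, the source in \eqref{eq:Theta} is $O(r^{2k-C})$. The remaining terms are commutators with the cutoffs. By interior estimates for \eqref{eq:Theta} on balls of radius comparable to $r$, they are controlled by the source and by the integral of $r^{-C}|\Theta|^2$ over the two sets
\[
\{t<\sigma(y)<t+3/\lambda,\ \tfrac34<\rho<2L\},\qquad\{y\in\Omega_{t_1},\ L/4<\rho<2L\}.
\]
On the first set $r$ is comparable to $e^{-a}$, so (b) gives $|\Theta|\lesssim r^k$. On the second set, \eqref{eq:outer} gives $|\Theta|\lesssim r^{k-C}+r^{k/10-C}\cN(y)$.

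The exponents $C$ do not depend on $k$. So for $k=k(n)$ large we get $S\lesssim1+e^{-a}S$, and hence $S\lesssim1$ for large $a$. Interior estimates now give
\begin{equation}\label{eq:poly}
\cN(y)\lesssim r^{-C},\qquad y\in\Omega_{t+3/\lambda}.
\end{equation}

\smallskip\noindent{\it Step 4: conclusion.} Put $t^+=t+5/a$ and $a^+=\sqrt2\,a$. Let $r^+,s^+$ be the corresponding quantities. On $\Omega_{t^+}$ we have $r^2\leq r^+$ and $r\leq e^{-6a}\leq(s^+)^2$.

Use \eqref{eq:taylor} with $j=N$ and $d=1$, together with \eqref{eq:poly} and Lemma \ref{lem:rigid}. For $t'\geq t^+$ this gives $\alpha(t')\lesssim r(t')^{5k-C}$. Hence $\alpha(t')\leq r(t')^{4k}\leq r^+(t')^{2k}$ when $k$ and $a$ are large.

By Step 1, $K$ is defined for $y\in\Omega_{t^+}$ and $|x-y|>s^+$. There \eqref{eq:outer} and \eqref{eq:poly} give $|\Theta|\lesssim(s^+)^{k-C}$, and so $|\Theta|\leq(s^+)^{k/2}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:local}]
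Fix $a$ so large that Lemma \ref{lem:step} applies and $\sum_{i\geq0}5/(2^{i/2}a)<\frac14$. Then take $\delta$ so small that $\mathcal H(\frac12,a)$ holds. This is possible by Lemma \ref{lem:mixed}, and because $A,E\to0$. Iterating Lemma \ref{lem:step} with this fixed $\delta$ gives $\alpha(\frac34)=0$. Thus $E=0$ in $\Omega_{3/4}$, which contains the original base point.
\end{proof}

\section{Linear equations on general manifolds}\label{sec5}

Two lemmas are needed before the proof of Theorem \ref{thm:linear}. The first is boundary determination, by the method of Lee and Uhlmann \cite{LU}.

\begin{lem}\label{lem:boundary}
Assume the hypotheses of Theorem \ref{thm:linear}, and let $z_0\in\Gamma$. After changing $P_2$ by an equivalence that preserves Cauchy data, the coefficients of $P_1$ and $P_2$ in suitable collar coordinates agree to infinite order along $\Gamma$ near $z_0$.
\end{lem}

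\begin{proof}
Take coordinates with $\nu=\partial_n$. The map $\Lambda_j:\varphi\mapsto\partial_nv_j^\varphi$ is pseudodifferential. Its principal symbol is the root $\zeta$ with negative real part of
\[
g^{nn}\zeta^2+2i\zeta\sum_{l<n}g^{nl}\xi_l-\sum_{l,l'<n}g^{ll'}\xi_l\xi_{l'}=0 .
\]
This determines $g_j$ along $\Gamma$ up to a factor, so we may assume that $g_1=g_2$ there. After the same change of coordinates on both sides, $g_1$ is in boundary normal form.

Say that $E=P_2-P_1$ has weight $k$ if its coefficients of order $i$ are $O(x_n^{k-2+i})$. This holds for $k=1$. Suppose that it holds for some $k\geq1$. Modulo terms of weight $k+1$, we can add to $E$ any of the operators
\[
[\Delta,\ x_n^{k+1}V(x')\cdot\partial],\qquad x_n^kh(x')\Delta,\qquad[\Delta,\ x_n^kB(x')],
\]
where $\Delta=\Delta_{g_1}$, $V$ is a vector, $h$ is a scalar and $B$ is a matrix. These come respectively from the diffeomorphism $x\mapsto x+x_n^{k+1}V$, from multiplication by $1+x_n^kh$, and from conjugation by $I+x_n^kB$. Choosing $h$, $V$ and $B$ in this order, we bring the leading part of $E$ to the form
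\[
x_n^kE_2(x',\partial')+x_n^{k-1}E_1(x',\partial')+x_n^{k-2}E_0(x').
\]
Here $E_i$ is tangential and homogeneous of order $i$, and $E_2$ is a trace free quadratic form.

For $k\geq2$ these changes preserve Cauchy data. By the symbol calculus for the Poisson operator, $\Lambda_2-\Lambda_1$ has order $1-k$ and principal symbol
\[
\int_0^\infty e^{-2|\xi|x_n}\big(-x_n^kE_2(\xi)+ix_n^{k-1}E_1(\xi)+x_n^{k-2}E_0\big)\,dx_n .
\]
This vanishes. By parity $E_1=0$. Then $E_2$ is constant on the unit sphere and trace free, so $E_2=0$ and $E_0=0$.

For $k=1$ the term $E_0$ is absent. Instead, the conjugation changes $\Lambda_2$ by the matrix $\pm B$, which takes the place of $E_0$ in the argument. Hence $E_1=E_2=0$ and $B=0$, so Cauchy data were preserved after all.

In both cases $E$ now has weight $k+1$. Induction and Borel's lemma finish the proof.
\end{proof}

The second lemma describes points by the values of solutions, as in the Poisson embedding of \cite{LLS}. Define $e(y):C_c^\infty(\Gamma,\R^m)\to\R^m$ by
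\[
e(y)\varphi=v^\varphi(y)\quad(y\in M'),\qquad e(y)\varphi=\partial_\nu v^\varphi(y)\quad(y\in\partial M\setminus\Gamma).
\]

\begin{lem}\label{lem:runge}
\begin{enumerate}
\item[(a)] If $y\neq y'$, then $(e(y),e(y'))$ maps onto $\R^{2m}$.
\item[(b)] If $y\in M'$, every $2$-jet at $y$ that satisfies $Pv(y)=0$ is the jet of some $v^\varphi$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose first that the points are not in $\Gamma$. Let $\ell$ be a linear functional of the quantities in question that annihilates all $v^\varphi$. Put $w(x)=\ell(G(x,\cdot))$, where $G$ is the Dirichlet Green kernel. Away from the given points, $w$ solves $P^tw=0$ and vanishes on $\partial M$. By Green's formula, $\partial_\nu w=0$ on $\Gamma$. So $w=0$ away from the given points.

In (a) this forces $\ell=0$, because of the poles of the Green and Poisson kernels. In (b), $w$ is a distribution supported at $y$, and $P^tw=\ell$ has order at most two. Hence $w$ has order zero, and $\ell$ is a linear function of $Pv(y)$.

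Now let $y\in\Gamma$. For (a), prescribe $\varphi(y)$, and then adjust $e(y')\varphi$ with data supported in $\Gamma\setminus\{y\}$. For (b), a $2$-jet that satisfies the equation is determined by the $2$-jet of $\varphi$ and the $1$-jet of $\partial_\nu v^\varphi|_\Gamma$. The latter can be prescribed with $\varphi$ vanishing near $y$. Indeed, the kernel of $\varphi\mapsto\partial_\nu v^\varphi$ has as leading singularity a nonzero scalar multiple of $|y-z|^{-n}$. So its rows and their first derivatives in $y$ are linearly independent as functions of $z\neq y$.
\end{proof}

Let $V$ be a matrix whose columns are $m$ solutions $v^\varphi$, chosen so that $e(y)$ maps their data to a basis. We call the components of the functions $V^{-1}v^\varphi$ \emph{ratios}. They are smooth near $y$, up to the boundary. For $y\in\partial M\setminus\Gamma$ this holds because both $V$ and $v^\varphi$ are divisible by a boundary defining function. By Lemma \ref{lem:runge}(b), at each point of $M'$ there are $n$ ratios that form a coordinate system. These conditions on the data are generic, so they can be met at a point of $M_1$ and a point of $M_2$ with the same data.

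We say that $x\in M_1$ and $y\in M_2$ are \emph{matched} if $\ker e_1(x)=\ker e_2(y)$. Equivalently, corresponding ratios take the same values at $x$ and $y$. Three facts follow:
\begin{itemize}
\item each point is matched with at most one point, by Lemma \ref{lem:runge}(a);
\item each point of $\Gamma$ is matched with itself;
\item a limit of matched pairs of interior points is a matched pair.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:linear}]
{\it Step 1: a common cap.} Use Lemma \ref{lem:boundary} to push both boundaries slightly outwards near $z_0$. This adds the same open cap $W_0$ to both manifolds, attached along a compact subset of $\Gamma$. The operators extend smoothly, with $P_1=P_2$ in $W_0$. If the cap is small, the extended Dirichlet problems are still uniquely solvable. Let $G_j$ be their Green kernels.

Consider a solution of the first extended problem with source in $W_0$. Its trace $\varphi$ on $\partial M_1$ is compactly supported in $\Gamma$. Replacing it on $M_1$ by $v_2^\varphi$ gives the solution of the second extended problem, because the Cauchy data agree. Hence $G_1=G_2$ in $W_0\times W_0$.

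Proposition \ref{prop:local} now gives an equivalence near $z_0$ that is the identity in $W_0$. By uniqueness in the Cauchy problem, it satisfies
\begin{equation}\label{eq:match}
v_2^\varphi\circ\Psi=c\,v_1^\varphi\qquad\text{for all }\varphi .
\end{equation}

By Lemma \ref{lem:runge}(a), all local equivalences in the interior that satisfy \eqref{eq:match} fit together into a single one, and its map $\Psi$ is injective. Let $U$ be the component of its domain that is adjacent to $z_0$. The union of $U$, $W_0$ and a neighbourhood of $z_0$ is connected. On this set, $G_1$ and the transform of $G_2$ are Green kernels of the same operator, and they agree on $W_0\times W_0$. By unique continuation they agree everywhere. Taking kernels with respect to Riemannian volume and using \eqref{eq:equiv}, we obtain in particular
\begin{equation}\label{eq:factor}
G_2(\Psi x,y_0)\,v_2^\varphi(\Psi x)=\mu(x)^{(n-2)/2}\,G_1(x,y_0)\,v_1^\varphi(x),\qquad x\in U,\ y_0\in W_0 .
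\end{equation}

\smallskip\noindent{\it Step 2: $U$ is the whole interior.} Suppose not. Then there is a small ball in $U$ whose boundary contains an interior point $z\notin U$. As $x\to z$ in $U$, the points $\Psi(x)$ converge to the unique point $y\in M_2$ matched with $z$. We have $y\notin\Gamma$.

\smallskip\noindent{\it Case 1: $y\in\partial M_2\setminus\Gamma$.} Choose ratios that are coordinates at $z$ and are smooth near $y$. They show that, near $y$, the map $\Psi^{-1}$ is the restriction of a map that is smooth up to the boundary.

By unique continuation, we can choose $y_0\in W_0$ with $G_1(z,y_0)\neq0$ and $\partial_\nu G_2(y,y_0)\neq0$. Let $\varrho$ be a boundary defining function of $M_2$. By Lemma \ref{lem:runge}(a), for generic $\varphi$ a generic component of \eqref{eq:factor} shows that $(\mu\circ\Psi^{-1})^{(n-2)/2}$ is $\varrho^2$ times a function that is smooth and positive near $y$. Hence
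\[
(\Psi^{-1})^*g_1=\varrho^{2b}g',\qquad b=2/(n-2),
\]
where the metric $g'$ is smooth up to the boundary. On planes tangent to the level sets of $\varrho$, the curvature of this metric is comparable to $-\varrho^{-2-2b}$. This is impossible, since $g_1$ has bounded curvature.

\smallskip\noindent{\it Case 2: $y$ is an interior point.} Use corresponding ratios as coordinates near $z$ and $y$, and the matrices $V_j$ as frames. Normalize the coefficient of $\partial_n^2$ to be one in both operators. Then the equivalence is the identity in $U$ near $z$, and the operators and their Green kernels agree there. Proposition \ref{prop:local} gives an equivalence near $z$. It satisfies \eqref{eq:match} by unique continuation. So $z\in U$, a contradiction.

\smallskip\noindent{\it Step 3: conclusion.} By symmetry, $\Psi$ maps onto the interior of $M_2$. If $x\to z\in\Gamma$, then $\Psi(x)\to z$, because $z$ is matched only with itself. The same holds for $\Psi^{-1}$. Ratio coordinates at $z$ show that $\Psi$, $\Psi^{-1}$ and $c=(V_2\circ\Psi)V_1^{-1}$ are smooth up to $\Gamma$.
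\end{proof}

\section{Nonlinear equations and contact transformations}\label{sec6}

The following elementary fact about Cauchy characteristics is what allows us to recognize $1$-jets from the boundary.

\begin{lem}\label{lem:cauchy}
Let $J$ be a submersion from a manifold to $J^1M$, and let $\mathcal D=\ker J^*\vartheta$. Then
\[
\ker dJ=\{X\in\mathcal D:\ d(J^*\vartheta)(X,X')=0\text{ for all }X'\in\mathcal D\}.
\]
The right side does not change if $J^*\vartheta$ is multiplied by an invertible matrix function.
\end{lem}

\begin{proof}
The map $dJ$ sends $\mathcal D$ onto $\ker\vartheta$. On $\ker\vartheta$, the differentials $dx^i,dp_i^a$ are linear coordinates. So the forms $d\vartheta^a=dx^i\wedge dp_i^a$ have no common null vector there, which proves the identity. The last claim holds because $d(c\,J^*\vartheta)=c\,d(J^*\vartheta)$ on $\mathcal D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
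{\it Step 1: linearization at every nearby solution.} For small $f$, the linearization of $F_j$ at $u_j^f$ has the form \eqref{eq:P} and trivial Dirichlet kernel. Its solution with boundary values $\varphi$ is
\[
v_j^{f,\varphi}=\frac d{d\tau}\Big|_{\tau=0}u_j^{f+\tau\varphi}.
\]
Differentiating $\Lambda_1=\Lambda_2$ at $f$, we see that Theorem \ref{thm:linear} applies. It gives $\Psi_f$ and $c_f$ with
\begin{equation}\label{eq:family}
v_2^{f,\varphi}\circ\Psi_f=c_f\,v_1^{f,\varphi}\qquad\text{for all }\varphi .
\end{equation}

Let $f$ vary near $0$ in a finite dimensional space $\cX\subset C_c^\infty(\Gamma,\R^m)$. By the implicit function theorem and Schauder theory, $u_j^f(x)$ and $v_j^{f,\varphi}(x)$ are smooth in $(f,x)$, and so are the ratios. Therefore limits of matched pairs remain matched when $f$ varies too. Since $M_2$ is compact and matched points are unique, $\Psi_f(x)$ is continuous in $(f,x)$. Ratio coordinates then show that $\Psi_f(x)$ and $c_f(x)$ are smooth in $(f,x)$, up to $\Gamma$.

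\smallskip\noindent{\it Step 2: construction of $\cC$.} Fix $x_0\in M_1'$. By Lemma \ref{lem:runge}(b), we can take $\cX$ so large that $(f,x)\mapsto j^2u_j^f(x)$ is a submersion to the manifold $\{F_j=0\}$, near $(0,x_0)$ for $j=1$ and near $(0,\Psi_0x_0)$ for $j=2$. Then the maps
\[
J_1(f,x)=j^1u_1^f(x),\qquad J_2(f,x)=j^1u_2^f(\Psi_fx)
\]
are submersions to $J^1M_1$ and $J^1M_2$ near $(0,x_0)$. On a tangent vector $(\varphi,\dot x)$ we have
\[
J_1^*\vartheta=v_1^{f,\varphi}(x),\qquad J_2^*\vartheta=v_2^{f,\varphi}(\Psi_fx).
\]
The motion of the base point does not contribute, because $\vartheta$ vanishes on every graph $j^1u$. So \eqref{eq:family} says that
\[
J_2^*\vartheta=c\,J_1^*\vartheta .
\]

By Lemma \ref{lem:cauchy}, $\ker dJ_1=\ker dJ_2$. Hence, near $(0,x_0)$, we have $J_2=\cC\circ J_1$ for a unique local diffeomorphism $\cC$. It preserves $\ker\vartheta$. This argument also applies when $x_0\in\Gamma$, since $J_1$ and $J_2$ pull back boundary defining functions to boundary defining functions. For $x\in\Gamma$ we have $J_1=J_2$, so $\cC$ is the identity over $\Gamma$.

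The germ of $\cC$ does not change when $\cX$ is enlarged. So the germs at the different points of $j^1u_1(M_1')$ are compatible, and they define a local diffeomorphism on a neighbourhood of this graph. It maps the graph diffeomorphically onto $j^1u_2(M_2')$, by $\Psi_0$. Therefore it is a diffeomorphism on a smaller neighbourhood. This proves (1).

Near $x_0$, the map $\cC$ sends the graph of $j^1u_1^f$ to that of $j^1u_2^f$. So it sends $j^2u_1^f(x)$ to $j^2u_2^f(\Psi_fx)$. These jets fill open subsets of $\{F_1=0\}$ and $\{F_2=0\}$, which proves (2).

\smallskip\noindent{\it Step 3: quasilinear equations.} Write $\cC(x,u,p)=(\tilde x,\tilde u,\tilde p)$, and fix a $1$-jet $\xi$ near the graph. The Hessians $H=(H^1,\dots,H^m)$ of the solutions $u_1^f$ through $\xi$ fill an open subset of the affine space $\{F_1(\xi,H)=0\}$. For such a solution, the chain rule gives
\[
d\Psi_f=B_0+\sum_aB_aH^a,\qquad B_a=\partial\tilde x/\partial p^a ,
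\]
where $B_0$ and $B_a$ depend only on $\xi$. By Theorem \ref{thm:linear}, this linear map is conformal from $g_1(\xi)$ to $g_2(\cC\xi)$. Neither metric depends on $H$.

Choose bases in which both metrics are multiples of the identity, and in which $d\Psi_f=I$ at one admissible $H$. Differentiating in $H^a$, we see that $B_aS+SB_a^t$ is a multiple of $I$ for every trace free symmetric $S$. By linearity this also holds for complex $S$. Take $S=\zeta\zeta^t$ with $\zeta\in\mathbb C^n$ and $\zeta\cdot\zeta=0$. The matrix
\[
(B_a\zeta)\zeta^t+\zeta(B_a\zeta)^t
\]
has rank at most $2<n$, so it is zero. Hence $B_a\zeta=0$. Null vectors span $\mathbb C^n$, and thus $B_a=0$.

So $\tilde x$ does not depend on $p$. Since $d\tilde u-\tilde p\,d\tilde x$ contains no $dp$, neither does $\tilde u$. On a small neighbourhood of the graph that is convex in $p$, the map $\cC$ is therefore induced by the diffeomorphism $(x,u)\mapsto(\tilde x,\tilde u)$.

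\smallskip\noindent{\it Step 4: the converse.} Let $\Gamma$ be the whole boundary, and let $f$ be small. Then $\cC(j^1u_1^f)$ is an integral manifold of $\vartheta$ that is $C^{1,\alpha}$-close to $j^1u_2$. So it is the graph $j^1u$ of a function $u$ that is $C^{2,\alpha}$-close to $u_2$. By (2), $u$ solves $F_2=0$. By (1), it has the same Cauchy data as $u_1^f$. Thus $u=u_2^f$ and $\Lambda_2(f)=\Lambda_1(f)$.
\end{proof}

\section{Minimal submanifolds and the Monge--Amp\`ere equation}\label{sec7}

\subsection{Minimal submanifolds}

\begin{proof}[Proof of Theorem \ref{thm:minimal}]
Identify collars of the two boundaries by normal coordinates. In i), let $\Gamma\subset\partial\Sigma_j$ be a small disc around the given point. In ii), let $\Sigma_1,\Sigma_2$ be corresponding leaves, and let $\Gamma$ be their whole boundary.

Let $\eta$ be the outward unit conormal of a minimal submanifold. The first variation of its volume, under a boundary deformation $X$ tangent to $\partial Y$, is the integral of $\langle\eta,X\rangle$ over its boundary. So the volume function determines the projection of $\eta$ to $T\partial Y$ over $\Gamma$. It then determines $\eta$ itself, which is a unit vector pointing outwards. Consequently, for deformations supported in $\Gamma$, the corresponding minimal submanifolds of $Y_1$ and $Y_2$ have the same tangent planes over $\Gamma$.

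Choose tubular coordinates $(x,u)\in\Sigma_j\times\R^m$ in which $\partial Y$ is $\{x\in\partial\Sigma_j\}$. Since $\Sigma_1$ and $\Sigma_2$ are tangent along $\Gamma$, we can make the two systems agree to first order along $\{x\in\Gamma\}$. This requires normal framings that agree over $\Gamma$. In i) they exist because $\Gamma$ is a disc. In ii) they are pulled back by the foliations.

Let $h$ be the metric induced on the graph of $u$. Applying $du-p\,dx$ to the mean curvature vector, we can write the minimal submanifold system as
\[
h^{il}(x,u,\nabla u)\,\partial_i\partial_lu+b(x,u,\nabla u)=0 .
\]
This is quasilinear and of Laplace type. The solution $u=0$ is nondegenerate, and we have just shown that $\Lambda_1=\Lambda_2$.

Theorem \ref{thm:main} gives a diffeomorphism $\Phi$ between connected neighbourhoods of $\Sigma_1'$ and $\Sigma_2'$, equal to the identity on $\partial Y$ near $\Gamma$. By the proof of that theorem, $\Phi$ locally maps the minimal graphs of $u_1^f$ conformally onto minimal graphs. At each point near $\Sigma_1'$, the tangent planes of these graphs fill an open set of $n$-planes.

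The quotient $\Phi^*\bar g_2(X,X)/\bar g_1(X,X)$ is constant on each of these planes. So it is constant on an open set of directions, and $\Phi^*\bar g_2=e^{2\phi}\bar g_1$ for some function $\phi$. A submanifold that is minimal for both $\bar g_1$ and $e^{2\phi}\bar g_1$ is tangent to $\nabla\phi$. Thus $\nabla\phi$ lies in all the planes of an open set, and so it vanishes. Since $\phi=0$ on $\Gamma$, the map $\Phi$ is an isometry. This proves i).

In ii) we obtain such an isometry near each whole leaf, equal to the identity on the boundary. It maps nearby leaves to minimal submanifolds with the same boundaries. By local uniqueness, these are the corresponding leaves of $Y_2$. Two isometries of a connected set that agree on an open piece of the boundary coincide. So the local isometries fit together into an isometry of the foliated sets. It is the identity in boundary normal coordinates, and therefore it extends over $Z$.
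\end{proof}

\subsection{The Monge--Amp\`ere equation}

\begin{proof}[Proof of Corollary \ref{cor:MA}]
The solutions $u_j$ are nondegenerate by the maximum principle. Let $\cC$ be given by Theorem \ref{thm:main}, on a connected neighbourhood of the graph. On the symplectic space $\ker\vartheta$, consider the primitive $n$-forms
\[
\omega_j=dp_1\wedge\dots\wedge dp_n-\psi_j\,dx^1\wedge\dots\wedge dx^n .
\]
On the Lagrangian plane $dp=H\,dx$, the form $\cC^*\omega_2$ is given by a polynomial in $H$ of degree at most $n$. This polynomial vanishes on an open piece of the irreducible hypersurface $\det H=\psi_1$. So it is a constant multiple of $\det H-\psi_1$. A primitive $n$-form is determined by its restrictions to Lagrangian planes. Hence $\cC^*\omega_2$ is a multiple of $\omega_1$.

Since $n\geq3$, the contraction of $\omega_j$ with a vector is decomposable exactly when the vector lies in $\{dx=0\}$ or in $\{dp=0\}$. So $\cC$ either preserves or interchanges these two subbundles. It preserves the first one over $\Gamma$, and hence it preserves both everywhere.

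Thus $\cC$ is induced by a point transformation $\Phi$. Moreover, through each point there is an open set of hyperplanes of $\R^{n+1}$ that $\Phi$ maps locally into hyperplanes. It follows that $d^2\Phi(X,X)$ is parallel to $d\Phi(X)$ for an open set of vectors $X$, and then for all $X$. So $\Phi$ maps lines to lines, and it is projective.

The map $\Phi$ fixes an open piece of $\Gamma\times\R$. By strict convexity, this piece is not contained in a finite union of hyperplanes. Hence $\Phi$ is the identity. Conclusions (1) and (2) of Theorem \ref{thm:main} now give $u_1=u_2$ and $\psi_1=\psi_2$.
\end{proof}

\end{document}
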